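\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\Supp}{supp}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\D}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\TT{\mathbb{T}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\la{\lambda}
\def\ka{\kappa}
\def\ep{\epsilon}
\def\dd{\mathrm{d}}
\def\cF{\mathcal{F}}
\def\cS{\mathcal{S}}
\def\cN{\mathcal{N}}
\def\cB{\mathcal{B}}
\def\sH{\mathsf{H}}
\def\sF{\mathsf{F}}
\def\fb{\mathfrak{b}}
\def\tO{\widetilde{O}}
\numberwithin{equation}{section}

\begin{document}

\title[Nonuniqueness near the Lions and Onsager thresholds]{Nonuniqueness near the Lions and Onsager thresholds for the Navier-Stokes equations in high dimensions}
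\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension, a weak solution of the unforced Navier-Stokes equations on $\TT^d$ satisfies the energy equality if it belongs to $L^4_{t,x}$ or to $L^3_tW^{1/3,3}$. We prove that $4$ and $1/3$ are the optimal dimension-free exponents. Given $\gamma<4$, in all sufficiently high dimensions we construct nonzero solutions with compact support in time that lie in $C_tW^{s,p}$ whenever $p(1+s)\le\gamma$. They come arbitrarily close to $C_tL^4$, to $C_tW^{1/3,3}$ and to $C_tH^1$, hence to the Leray class, and they satisfy the equations almost everywhere. The proof is a convex integration scheme in which Mikado flows are grown from small seeds by the potential flow of fast vortex rings and then left to decay by viscosity.
\end{abstract}

\maketitle

\section{Introduction}
We consider the unforced Navier-Stokes equations with unit viscosity on $\TT^d=\RR^d/\ZZ^d$:
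\begin{equation}\label{NSE}\tag{NSE}
\partial_tu-\Delta u+\D(u\otimes u)+\nabla\mathsf p=0,\qquad \D u=0 .
\end{equation}

\begin{definition}
A weak solution is a divergence-free, zero-mean field $u\in C([0,1];L^2(\TT^d))$ such that $\iint u\cdot(\partial_t\varphi+\Delta\varphi+u\cdot\nabla\varphi)=0$ for all divergence-free $\varphi\in C_c^\infty(\TT^d\times(0,1))$.
\end{definition}

Smooth solutions obey the energy equality
\begin{equation}\label{EE}\tag{E.E.}
\|u(t)\|_2^2+2\int_0^t\|\nabla u\|_2^2\,dt'=\|u(0)\|_2^2 .
\end{equation}
A weak solution can violate it if the nonlinear term carries energy to or from infinite frequency. Two classical conditions rule this out.

\begin{proposition}[\cite{Lions,Galdi,CET,DR,CCFS}]\label{prop:rigid}
Let $d\ge2$. A weak solution in $L^4_{t,x}$ or in $L^3_tW^{1/3,3}$ belongs to $L^2_tH^1$ and satisfies \eqref{EE}. In particular it vanishes if $u(0)=0$.
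\end{proposition}

The short proof is recalled in Appendix \ref{app:rigid}. It does not depend on $d$. The spaces $L^4$, $W^{1/3,3}$ and $H^1$ all lie on the curve $p(1+s)=4$ in the scale $W^{s,p}$. This paper shows that \eqref{EE} can fail arbitrarily close to that curve.

Our starting point is the paper of Luo \cite{Luo}, who constructed nonzero stationary solutions in $H^\beta(\TT^d)$, $\beta<1/200$, for $d\ge4$. Luo asked how regular a flow can be if its energy flux balances the viscous dissipation, and related this to Onsager's conjecture. Luo also proposed to approach the Leray class $L^\infty_tL^2\cap L^2_tH^1$ by finding the smoothest space in which uniqueness fails.

\subsection{Background and previous works}

\subsubsection{The energy equality}
The condition $L^4_{t,x}$ is due to Lions \cite{Lions} and was extended by Shinbrot \cite{Shinbrot}. Galdi \cite{Galdi} showed that the solution need not be assumed to lie in the Leray class. Conditions involving one third of a derivative come from the rigid half of Onsager's conjecture \cite{CET,DR,CCFS,CL20}. For the Euler equations the exponent $1/3$ is optimal by Isett's theorem \cite{Isett}. Its optimality for the unforced viscous equations has been open, as has that of the exponent $4$.

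\subsubsection{Convex integration}
The method of De Lellis and Sz\'ekelyhidi \cite{DLS} was first applied to \eqref{NSE} by Buckmaster and Vicol \cite{BV}, whose solutions lie in $C_tH^\beta(\TT^3)$ for a small $\beta>0$; see also \cite{BCV}. Stationary solutions in three dimensions are constructed in \cite{CL19,Zhao}. Cheskidov and Luo \cite{CL22} reached $L^p_tL^\infty$ for all $p<2$. Nguyen and Wang \cite{NW} recently obtained $C_tW^{1,p}(\TT^3)$ with $p$ slightly above $6/5$, using the moving vortices of Bru\`e, Colombo and Kumar \cite{BCK}. Coiculescu and Palasek \cite{CP} and Cheskidov, Dai and Palasek \cite{CDP} built inverse cascades out of Mikado flows that decay by viscosity. For the Euler equations, intermittent schemes give $C_tH^s$ for all $s<1/2$ \cite{BMNV,NV}. We know of no solution of \eqref{NSE} in the literature, in any dimension, that violates \eqref{EE} and belongs to $L^3_{t,x}$ or to $L^2_tH^{1/2}$.

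\subsubsection{Leray-Hopf solutions}
Their nonuniqueness was proved with a force in \cite{ABC}. Unforced examples are given in \cite{HWY}, with computer assistance, and in \cite{HQSZ}. These examples come from an instability at a singular initial datum. They satisfy \eqref{EE}, so they do not bear on the question studied here.

\subsection{Main results}

\begin{theorem}\label{thm:main}
For every $\gamma\in(3,4)$ there is $d_0$ such that the following holds for all $d\ge d_0$. Let $\bar u\in C^\infty(\TT^d\times[0,1])$ be divergence-free with zero mean, and let it solve \eqref{NSE} for $t$ outside a compact interval $I\subset(0,1)$. Then for every $\eta>0$ there is a weak solution $u$ such that
\begin{equation}\label{eq:class}
u\in C([0,1];W^{s,p}(\TT^d))\qquad\text{for all $s\ge0$, $p\ge1$ with $p(1+s)\le\gamma$},
\end{equation}
$\sup_t\|u(t)-\bar u(t)\|_1\le\eta$, and $u(t)=\bar u(t)$ whenever $\dist(t,I)\ge\eta$.
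\end{theorem}

\begin{corollary}\label{cor:main}
Let $\varepsilon>0$ be small and let $d$ be sufficiently large. There is a nonzero weak solution, compactly supported in time, with
\[
u\in C_t\big(H^{1-\varepsilon}\cap L^{4-\varepsilon}\cap W^{1/3-\varepsilon,3}\cap W^{2,4/3-\varepsilon}\big).
\]
Every smooth, divergence-free, zero-mean datum has infinitely many weak solutions in this class.
\end{corollary}

\begin{proof}
Take $\gamma$ close to $4$. For the first claim take $\bar u\ne0$ with compact support in time, and $\eta$ small. For the second, cut off the local smooth solution in time and add integer multiples of a fixed divergence-free field supported at later times.
\end{proof}

Thus neither exponent in Proposition \ref{prop:rigid} can be lowered. The supremum of the $p$ for which a nonzero solution in $C_tL^p$ starts from rest is at most $4$ in every dimension, and it tends to $4$ as $d\to\infty$. The same holds for the exponent $1/3$ in the scale $C_tW^{s,3}$. The solutions are also strong in the sense that $\partial_tu$, $\Delta u$, $u\cdot\nabla u$ and $\nabla\mathsf p$ all belong to $C_tL^{\gamma/3}$, so that \eqref{NSE} holds almost everywhere. Repeating a compactly supported solution gives nonzero time-periodic solutions of the same regularity.

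The result has limits. The dimension $d_0$ is very large and tends to infinity as $\gamma\to4$, so we do not determine the threshold in any fixed dimension. Our solutions are not stationary, and we do not reach the Leray class itself.

\subsection{Comments on the role of viscosity and dimension}\label{sec:heur}
This subsection is heuristic. Let $K$ be the ratio of two consecutive frequencies. A modulated Mikado flow leaves errors of relative size $K^{-1}$, which leads at best to $H^{1/2}$. To approach $H^1$, all errors must have relative size $K^{-2}$.

Use units in which the new Mikado flows have thickness $1$. The old flow then has speed $K$ and varies over distances $K$. We use Mikado flows of speed $K$ and let them evolve for their viscous lifetime $1$. Their stress has time integral $K^2$, so an error is acceptable if its time integral is $1$. Diffusion lets us solve the equations to this accuracy. The remaining difficulty is to start the Mikado flow, since doing so with a force leaves an error of time integral $K$.

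We start it by vortex stretching. Vortex rings of size $1$ and speed $K^2$ fly past the Mikado flow without touching it. Outside its core a ring is a potential flow, and its passage leaves a permanent shear of the fluid, the drift of Darwin \cite{Darwin}. A suitable sequence of such shears turns seeds of size $1$ into a flow of size $K$. The conversion of one velocity component into another by a drift is familiar from the theory of Craik and Leibovich \cite{CrL}. A passage lasts a time $K^{-2}$, so during it we may ignore every term of size $K^2$. This includes the viscous term of the ring and the self-interaction of the growing flow. The rings play a different role from those in \cite{BCK,NW}: their own mean stress is a small error.

High dimension is used three times. Sheets of codimension $m$ and volume fraction $\phi$ have spacing $\phi^{-1/m}$, which diffusion crosses quickly when $m$ is large. With $N$ spare directions, an amplification by $K$ needs only about $K^{1/N}$ passages. Finally, each generation can be made thin in directions along which the previous one hardly moves.

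\subsection{Notation}
\begin{itemize}
\item Constants in $\lesssim$ and $\sim$ may depend on $d$, $\bar u$, the number $\ep$ fixed below and the order of a derivative. They do not depend on the stage $q$ or on the large parameter $K_0$. \emph{The letter $C$ in an exponent is an absolute constant}, independent of all of these.
\item For a set $B$ of coordinates, $x_B$ and $u^B$ are the corresponding components. We write $\Supp\xi$ for the set of nonzero coordinates of a vector, $\TT^d_\la=\RR^d/\la\ZZ^d$, and $f\odot g=f\otimes g+g\otimes f$.
\item $\PP$ is the Leray projection. $\mathcal R$ is the usual multiplier of order $-1$ with symmetric values such that $\D\mathcal Rf=f$ when $f$ has zero mean. We write $f\equiv g$ if $f-g$ is a gradient.
\item Vector fields are identified with $1$-forms. Thus $(\iota_f\dd g)_i=f_j(\partial_jg_i-\partial_ig_j)$, the Lie derivative is $\mathcal L_fg=\iota_f\dd g+\nabla(f\cdot g)$, and $T_*g=(T^{-1})^*g$. For divergence-free fields,
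\begin{equation}\label{eq:lamb}
\D(f\odot g)\equiv\iota_f\dd g+\iota_g\dd f .
\end{equation}
\end{itemize}

\subsection{Plan of the paper}
Section \ref{sec:outline} states the iteration and deduces Theorem \ref{thm:main}. Section \ref{sec:rings} treats the rings and the amplification. Section \ref{sec:pulse} constructs the building block, and Section \ref{sec:proof} proves the iteration. The appendices contain the existence of the rings and the proof of Proposition \ref{prop:rigid}.

\section{Outline of the construction}\label{sec:outline}

\subsection{The Navier-Stokes-Reynolds system}
We construct smooth pairs $(u_q,R_q)$ on $\TT^d\times\RR$, with $u_q$ of zero mean and $R_q$ symmetric, such that for $t\in[0,1]$
\begin{equation}\label{NSR}\tag{NSR}
\partial_tu_q-\Delta u_q+\D(u_q\otimes u_q)\equiv\D R_q,\qquad\D u_q=0 .
\end{equation}

Fix $\ep>0$, smaller than an absolute constant and with $44\ep<4-\gamma$. Set
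\[
j_*=\lceil\ep^{-1}\rceil,\quad k_0=\lceil4\ep^{-2}\rceil,\quad J=\lceil10\ep^{-2}\rceil,\quad N=\lceil\ep^{-3}\rceil,
\]
\begin{equation}\label{eq:m}
m_0=\lceil100\ep^{-4}\rceil,\qquad m_j=m_0N(5m_{j-1}+2N+8)\quad(1\le j<j_*).
\end{equation}
Choose disjoint sets of coordinates $G_0,\dots,G_{j_*-1}$. The set $G_j$ consists of a set $Y_j$ of $N+2$ coordinates and of five \emph{blocks} of $m_j$ coordinates each. This is possible if $d\ge d_0:=\sum_j|G_j|$. The indices of $G_q$, $Y_q$ and $m_q$ are read modulo $j_*$. The step from $q$ to $q+1$ is called \emph{exceptional} if $j_*$ divides $q$.

Let $K_0$ be a large power of $2$. Let $K_q$, $\la_q$, $\delta_q$, $\ka_q$ be the powers of $2$ nearest to
\[
K_0^{(1+\ep)^q},\qquad K_q^{2+1/\ep},\qquad K_q^{-\ep^2},\qquad K_q^{\ep^3},
\]
respectively. Then $M_q:=K_{q+1}/K_q\sim K_q^\ep$ and $\la_{q+1}/\la_q\sim K_qM_q^2$. Define $r_0=\la_0^{-3/2}$ and
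\begin{equation}\label{eq:r}
\la_{q+1}^4r_{q+1}=M_q^5\la_q^4r_q\times\begin{cases}K_q&\text{if the step is exceptional,}\\1&\text{otherwise.}\end{cases}
\end{equation}
Since $(1+\ep)^{j_*}\ge2$, the product of the exceptional $K_i$ with $i<q$ is at most $K_q^3$. Hence
\begin{equation}\label{eq:rbound}
\la_q^{-4}\le r_q\le\min\{\la_q^{-3/2},\ \la_0^3K_q^8\la_q^{-4}\}.
\end{equation}

The \emph{variables of level $q$} are obtained by replacing $u$ and $R$ with $\la_q^{-1}u(x/\la_q,t/\la_q^2)$ and $\la_q^{-2}R(x/\la_q,t/\la_q^2)$. This preserves \eqref{NSR} and changes the torus to $\TT^d_{\la_q}$. In these variables put
\[
\mathcal D_q=(\delta_q^{-1}K_q\nabla,\ \delta_q^{-2}\partial_t),\qquad[f]=\max_{k\le k_0}|\mathcal D_q^kf| .
\]
Let $\Box_q$ be the centered space-time box with side $\ka_qK_q$ in the coordinates of $G_{q-1}$, side $K_q^2$ in the other coordinates, and side $\ka_q/\delta_q$ in time. For any box $\Box$ let
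\[
\|f\|_\Box=\sup_t\fint\ \sup_{(x,t)+\Box}|f|\ dx .
\]
Let $I_0=I$ and let $I_{q+1}$ be the closed $\la_q^{-1}$-neighborhood of $I_q$, in the original time variable. The inductive hypotheses are the following, the first three in the variables of level $q$.
\begin{enumerate}
\item[(H1)] $[u_q]\le\delta_qK_q$ and $[R_q]\le1$.
\item[(H2)] $\|[R_q]\|_{\Box_q}\le r_q$.
\item[(H3)] On each translate of $2\Box_q$, at least three blocks $B$ of $G_q$ satisfy $[u_q^B]\le\delta_q$.
\item[(H4)] $u_q=\bar u$ and $R_q=0$ at times outside $I_q$.
\end{enumerate}

\begin{proposition}\label{prop:main}
Let $K_0$ be sufficiently large. If $(u_q,R_q)$ solves \eqref{NSR} and satisfies (H1)--(H4), then there is a solution $(u_{q+1},R_{q+1})$ satisfying (H1)--(H4) at level $q+1$. In the variables of level $q$, for $k\le3$ and all $t$,
\begin{equation}\label{eq:incr}
|\nabla^k(u_{q+1}-u_q)|\le K_q^3,\qquad\fint|\nabla^k(u_{q+1}-u_q)|\,dx\le K_q^3r_q .
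\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Extend $\bar u$ to a smooth divergence-free field with compact support in $t\in\RR$. Let $u_0=\bar u$. Let $R_0=\mathcal R\PP(\partial_t\bar u-\Delta\bar u+\D(\bar u\otimes\bar u))$ on $[0,1]$, extended by zero. At level $0$ we have $[u_0]\lesssim\la_0^{-1}$ and $[R_0]\lesssim\la_0^{-2}$, so the hypotheses hold for large $K_0$.

Iterate Proposition \ref{prop:main} and return to the original variables. Let $p(1+s)\le\gamma$. Interpolation, \eqref{eq:incr}, \eqref{eq:rbound} and $K_q\le\la_q^\ep$ give
\[
\|u_{q+1}-u_q\|_{C_tW^{s,p}}\lesssim_{s,p}\la_q^{1+s}K_q^3r_q^{1/p}\le\la_0^3K_q^{11}\la_q^{1+s-4/p}\le\la_0^3\la_q^{11\ep-(4-\gamma)/4}.
\]
So $u_q$ converges in all the spaces \eqref{eq:class}, which include $C_tL^2$. Since $\|R_q\|_{C_tL^1}\le\la_q^2r_q\to0$, the limit $u$ is a weak solution. Finally $\|u-\bar u\|_{C_tL^1}\le\sum_qK_q^3\la_q^{-1/2}$. Both this sum and $\sum_q\la_q^{-1}$ are less than $\eta$ for large $K_0$.
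\end{proof}

\subsection{The perturbation}
The increment $u_{q+1}-u_q$ is a sum of \emph{pulses} and of temporal correctors. A pulse has the form
\[
v=U+w^f+w^p .
\]
The field $U$ is an array of vortex rings on a thin front, which moves in the directions $Y_q$. The field $w^f$ is the flow being amplified inside the front. The principal part $w^p$ is the decaying Mikado flow behind the front. It is thin in the coordinates of a block supplied by (H3).

A ring must fly a distance $K_q^2$ to be worth creating, which is why (H2) uses long boxes. The rings must be localized in the short directions $G_{q-1}$, and this is affordable only if $m_q\gg m_{q-1}$. In an exceptional step this fails. There we omit $U$ and $w^f$ and accept the loss $K_q$ in \eqref{eq:r}.

\section{Vortex rings and amplification}\label{sec:rings}
In this section the constants depend on the dimension $n$, but not on the large parameters $\sigma$ and $\ka$.

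\subsection{The rings and their drift}
Fix a unit vector $e\in\RR^n$. Write $x=x'+ye$ with $x'\perp e$, and $r=|x'|$. For an axisymmetric function $\mathsf v$, the field
\[
\mathcal V[\mathsf v]=\big((n-1)\mathsf v+r\partial_r\mathsf v\big)e-(\partial_y\mathsf v)x'
\]
is divergence-free, with Stokes stream function $r^{n-1}\mathsf v$. The next lemma is proved in Appendix \ref{app:ring}.

\begin{lemma}\label{lem:ring}
Let $n\ge3$. There is a smooth axisymmetric $\mathsf v$ with $|\nabla^k\mathsf v|\lesssim(1+|x|)^{-n-k}$ such that $V=\mathcal V[\mathsf v]$ satisfies
\begin{equation}\label{eq:ring}
V=\mu+\nabla\phi=\PP\mu,\qquad\iota_{V-e}\dd\mu=\nabla\pi .
\end{equation}
Here $\mu$ and $\pi$ are smooth, axisymmetric and compactly supported, and $\phi\to0$ at infinity. Moreover $V\ne0$ when $y=0$ and $r$ is large.
\end{lemma}

Thus $V(x-te)$ solves the Euler equations. For a vector $\mathbf c$ and $\rho>0$, let $V_{\mathbf c,\rho}(x)=|\mathbf c|V(x/\rho)$, with the axis rotated to the direction of $\mathbf c$. Define $\mu_{\mathbf c,\rho}$ in the same way, and $\pi_{\mathbf c,\rho}$ with the factor $|\mathbf c|^2$. Then \eqref{eq:ring} holds with $\mathbf c$ in place of $e$.

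Let $\chi$ be a radial cutoff, equal to $1$ for $|x|\le1/(20n)$ and to $0$ for $|x|\ge1/(10n)$. Put $V^\sigma=\mathcal V[\chi(\cdot/\sigma)\mathsf v]$. Let $\Phi_t$ be the flow of $V^\sigma(x-te)$ started at $t=-\infty$.

\begin{lemma}\label{lem:drift}
There is $\mathsf r$ such that $\mu$ and $\pi$ are supported in $\{|x|\le\mathsf r-3\}$ and the following holds on $\{r\ge\mathsf r\}$. We have $|\Phi_t(x)-x|\le1$, and the derivatives of $\Phi_t$ and of its inverse are bounded uniformly in $t$ and $\sigma$. Moreover
\[
\Phi_\infty(x)=x+g_\sigma(r)e,\qquad|g_\sigma^{(k)}(r)|\lesssim r^{1-n}.
\]
The function $g_\sigma$ vanishes for $r\ge\sigma/10$ and converges pointwise to a positive function as $\sigma\to\infty$.
\end{lemma}

\begin{proof}
In the frame of the ring, a particle far from the axis has axial velocity at most $-1/2$. So $\int|\nabla^kV^\sigma|\,dt\lesssim r^{1-n}$ along its path, and Gr\"onwall's inequality gives the bounds. The stream function $r^{n-1}(\chi(x/\sigma)\mathsf v-\frac1{n-1})$ is constant along the path. Hence the particle returns to its initial distance from the axis. As $\sigma\to\infty$, its displacement tends to $\int V\cdot e\,dt$, taken along a path of $V-e$. On that path $V=\nabla\phi$, so $\frac{d}{dt}\phi=|V|^2-V\cdot e$. Therefore $\int V\cdot e\,dt=\int|V|^2dt>0$.
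\end{proof}

\subsection{Amplification}
We work on $\TT^n_\sigma$. We single out $m$ coordinates $z$ and $N$ other coordinates $y_1,\dots,y_N$, where $m\ge N+2$. Let $\sigma$ and $\ka$ be large integers, with $\ka$ at most a fixed power of $\sigma$.

A \emph{packet of size $\beta$} is a function or $1$-form $\operatorname{Re}(e^{i\ka z_1}f)$, where $f$ is supported in $\{|z|\le1\}$ and $|\nabla^kf|\lesssim\beta$ for all $k$. A \emph{passage} is a map
\[
T(x)=x+g(x)e_{y_j},\qquad g(x)=g_\sigma(\dist(x,l)),
\]
where $l$ is a closed line of direction $e_{y_j}$ at distance at least $\mathsf r$ from $\{|z|\le1\}$. Passages preserve $z$ and map packets to packets. If $\alpha$ is independent of $y_j$, then
\begin{equation}\label{eq:push}
T_*\alpha=\alpha-\alpha_{y_j}\,\dd g .
\end{equation}
A \emph{chain} of length $L$ is a sequence of packets $\alpha_0,\dots,\alpha_L$ together with maps $T_1,\dots,T_L$, each a passage or the identity, such that every $\alpha_\nu-(T_\nu)_*\alpha_{\nu-1}$ is a packet of size $\ka^{-N}$.

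\begin{proposition}\label{prop:amp}
Let $f$ be a $1$-form packet of size $1$ that is independent of $y_1,\dots,y_N$ and has no components along them. There is a chain from $0$ to $f$ of length $L\lesssim\ka\sigma^{N(n-m+2)}$ whose members have size $\sigma^N$.
\end{proposition}

\begin{proof}
Let $\mathcal E_j$ be the set of $1$-form packets that are independent of $y_{j+1},\dots,y_N$ and have no components along them. We prove the following claim by downward induction on $j$.

\emph{If $\alpha,f\in\mathcal E_j$ and $f$ has size $\ka^{-j}$, there is a chain from $\alpha$ to $\alpha+f$, of length at most $L_j$, whose members differ from $\alpha$ by packets of size $\sigma^N$. Here $L_N=1$ and $L_j\lesssim\sigma^{n-m}(L_{j+1}+\ka\sigma^{2N})$.}

The case $j=0$ is the proposition. For $j=N$ one step with $T_1=\Id$ suffices. Let $j<N$ and $k=N-j-1$. Denote by $\hat x$ the coordinates other than $y_{j+1},\dots,y_N$, and put
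\[
\bar g_\sigma(s)=\int_{\RR^k}g_\sigma\big(\sqrt{s^2+|y|^2}\big)\,dy,\qquad s\ge\mathsf r .
\]
By Lemma \ref{lem:drift}, these functions have uniformly bounded derivatives and converge to a positive function that tends to $0$ at infinity. So there is $s_0\ge2\mathsf r+10$ with $|\bar g_\sigma'(s_0)|\gtrsim1$ for all large $\sigma$.

Fix a basis of the $\hat x$-space consisting of unit vectors $\omega$ close to $e_{z_1}$. Let $\hat x_0$ be a point with $|z|\le1$. The points $p=\hat x_0-s_0\omega$ are at distance at least $\mathsf r$ from $\{|z|\le1\}$. The differentials of the functions $\bar g_\sigma(|\hat x-p|)$ form a basis, with uniform bounds, on a ball of fixed radius about $\hat x_0$. A partition of unity therefore gives
\[
f=\sum_i\vartheta_i\,\dd\bar g_i,\qquad\bar g_i=\bar g_\sigma(|\hat x-p_i|),
\]
with $\lesssim\sigma^{n-m}$ terms. The $\vartheta_i(\hat x)$ are scalar packets of size $\ka^{-j}$ whose supports have bounded overlap. We add these terms one at a time. Let $\alpha'\in\mathcal E_j$ be the current form.

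First use the induction hypothesis to add
\[
f_i=-\ka^{-1}\sigma^{-k}\vartheta_i\,\dd y_{j+1}\in\mathcal E_{j+1},
\]
which has size $\ka^{-j-1}$. Next take the $\sigma^{2k}$ lines of direction $e_{y_{j+1}}$ on which $\hat x=p_i$ and $(y_{j+2},\dots,y_N)\in\sigma^{-1}\ZZ^k/\sigma\ZZ^k$. Apply the passage along each of them $\ka$ times. The form stays independent of $y_{j+1}$, and its $y_{j+1}$-component does not change, so \eqref{eq:push} applies each time. The accumulated change always has size $\sigma^k$.

By Poisson summation, the sum of the functions $g$ over these lines is $\sigma^k\bar g_i$ on $\{|z|\le1\}$, up to an error smaller than every power of $\sigma^{-1}$, with all derivatives. We have thus reached $\alpha'+f_i+\vartheta_i\dd\bar g_i$, up to a packet of size $\ka^{-N}$, which we remove in one step. The resulting form lies in $\mathcal E_{j+1}$. Finally use the induction hypothesis to add $-f_i$. Counting the steps gives the bound on $L_j$.
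\end{proof}

\section{Pulses}\label{sec:pulse}

\subsection{Setting}\label{sec:setting}
From now on we use the variables of level $q$ and drop the index from $\la,K,M,\delta,\ka,m$. Since $\ep$ is small and $K_0$ is large,
\[
\log\la\le\ka,\qquad\ka^C\le\delta^{-1/4},\qquad\delta^{-C}\le M^{1/2}
\]
for each of the finitely many absolute constants $C$ below. Put
\[
a=\delta K,\qquad c=\delta a^2,\qquad\ell(x)=\sum_{i\in Y_q}x_i .
\]
Let $\theta(t)$ be a cutoff at scale $\la$, equal to $1$ within distance $\la/3$ of $I_q$ and to $0$ beyond distance $\la/2$. Let $\Theta'=\theta$, with $\Theta(t)=t$ on $I_q$. The \emph{phase} is
\[
\tau=\Theta(t)-\ell(x)/c\pmod{\ka^3}.
\]
It is well defined on $\TT^d_\la$ because $c\ka^3$ divides $\la$. Brackets $\langle\cdot\rangle$ denote the average in $\tau$ over a period.

We use three sets of normalized derivatives:
\[
D=(\ka^{-1}\nabla,(c\ka)^{-1}\partial_t),\qquad D_s=(K\nabla,\delta^{-1}\partial_t),\qquad D_\tau=(D_s,(c\ka)^{-1}\partial_\tau).
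\]
We write $f=O(g)$ if $|D^kf|\lesssim g$ pointwise for every $k$, and $f=O_s(g)$ if the same holds with $D_s$. We write $\tO(g)$ for $O(\delta^{-C}g)$. A field is \emph{negligible} if it is $O(K^{-k})$ for every $k$.

Let $\Box'$ be the box with side $\ka^{-1}$ in the coordinates of $G_q$, side $K$ in the others, and side $(c\ka)^{-1}$ in time. We write $f\in\cF(\beta)$ if, for every $k$,
\[
\|D^kf\|_\infty\lesssim\delta^{-C}\beta,\qquad\|D^kf\|_{\Box'}\lesssim\delta^{-C}\beta\,r_qK^{-4}.
\]
The acceptable errors are those in $\cF(K^2)$. The product of a field in $\cF(\beta)$ with one that is $\tO(\beta')$ lies in $\cF(\beta\beta')$.

Let $\mathsf k(x)=\min(|x|^{-d},\ka^{1/2}|x|^{1/2-d})$ on $\TT^d_\la$, so that $\int\mathsf k\sim\log\la$. A \emph{weight} is a function $h(x,t)$ with
\begin{equation}\label{eq:weight}
\la^{-5}\le h\lesssim1,\qquad\sup_{(x,t)+\Box_q}h\lesssim h(x,t),\qquad\mathsf k*h\lesssim h\log\la,\qquad\sup_t\fint h\,dx\lesssim r_q .
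\end{equation}
Let $g$ be a constant multiple of a weight. A function $S(x,t,\tau)$, periodic in $\tau$ and supported at times where $\theta=1$, belongs to $\cS(g)$ if, for every $k$,
\begin{equation}\label{eq:S}
\big\langle|D_\tau^kS|\big\rangle\lesssim g(x,t),\qquad\Big\langle\sup_{x,t}|D_\tau^kS|\Big\rangle\lesssim\sup g .
\end{equation}
The fundamental theorem of calculus in $\tau$ gives
\begin{equation}\label{eq:Ssup}
|D_\tau^kS|\lesssim c\ka^4g .
\end{equation}
We identify $S$ with the field $S(x,t,t-\ell(x)/c)$. A Fourier multiplier acts on $S$ through the functions $x\mapsto S(x,t,s-\ell(x)/c)$, $s\in\RR$. This action commutes with $D_\tau$ and with $\langle\cdot\rangle$.

Let $P_\Lambda$ be a smooth radial Fourier cutoff, equal to $1$ at frequencies below $\Lambda/2$ and to $0$ above $\Lambda$. Put
\[
P=P_{1/\ka},\qquad Q=1-P,\qquad P_0=P_{1/(4\ka)}.
\]
Below, $B$ is a block of $G_q$ and $\sigma$ is a power of $2$ with $K^{1/m}\le\sigma\lesssim\la^{6/m}$. By \eqref{eq:m}, $\sigma\le\ka^{1/8}$. We set $\varpi(z)=(1+|z|)^{-m}$ on $\TT^m_\sigma$, so that $\int\varpi\lesssim\log\sigma$. As a function of $x$, $\varpi$ means $\varpi(x_B)$.

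\begin{lemma}\label{lem:tools}
\leavevmode
\begin{enumerate}
\item[(i)] We have
\begin{gather*}
|\PP f|+|Pf|\lesssim|f|+\mathsf k*(|f|+\ka^{-1}|\nabla f|),\\
|Qf|\lesssim\ka\,\mathsf k*|\nabla f|,\qquad|\mathcal R(1-P_0)f|\lesssim\ka\,\mathsf k*|f| .
\end{gather*}
These operators preserve $\cF(\beta)$, and $\PP$ and $P$ map $\cS(g)$ into $\cS(\ka g)$.
\item[(ii)] Suppose that a weight satisfies $h\gtrsim a^2\sigma^{-m}$ on a set $\Omega$. Let $\varphi\ge0$ be a function on $\TT^m_\sigma$ and $\omega\ge0$ a function of $\tau$. Let $\varphi^*$ and $\omega^*$ be their suprema over neighborhoods of radius $d/\ka$ and $d/(c\ka)$. Then
\[
\|1_\Omega\,\varphi(x_B)\,\omega(\tau)\|_{\Box'}\lesssim r_qa^{-2}\langle\omega^*\rangle\int\varphi^* .
\]
In particular, also for translates of $\varpi$,
\begin{equation}\label{eq:count}
\tO(\varpi1_\Omega)\subset\cF(K^2),\qquad\tO\big(\beta\varpi1_\Omega1_{\{|c\tau|\le\ka^4\}}\big)\subset\cF(\beta).
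\end{equation}
\item[(iii)] Let $\Gamma$ be a fixed lattice spanning a subspace $\mathsf E\subset\RR^d$. Let $f(x,\zeta)$ be $\sigma\Gamma$-periodic in $\zeta$, with zero mean over every translate of $\mathsf E/\sigma\Gamma$. Suppose $|\nabla_x^kf|\lesssim K^{k'-k}$ for some $k'$ and all $k$. Then $P[f(x,x)]$ is smaller than every power of $K^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) These are the usual kernel bounds. For $\PP$, use the cancellation of the kernel on $|x|\le1/\ka$. The consequences follow from \eqref{eq:weight} and the translation invariance of the norms.

(ii) Tile space-time by translates of $\Box_q$. At a fixed time, the fraction of tiles meeting $\Omega+\Box'$ is $\lesssim r_q\sigma^m/a^2$ by Chebyshev's inequality. A tile contains a whole number of periods in $x_B$ and in $x_{Y_q}$. So the mean of $\varphi^*\omega^*$ over it is $\sigma^{-m}\langle\omega^*\rangle\int\varphi^*$.

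(iii) Write $f=\Delta_{\mathsf E}^kf_k$, with the Laplacian taken in $\zeta$. Then $f_k$ obeys the bounds of $f$ multiplied by $\sigma^{2k}$. On the diagonal, $\nabla_\zeta$ is the total derivative minus $\nabla_x$. Moving the total derivatives to the kernel of $P$ gives the bound $K^{k'}(\sigma/\ka)^{2k}$.
\end{proof}

In our uses of (iii), the derivatives of the field have the same form as the field, so the conclusion is that $P[f(x,x)]$ is negligible.

\subsection{The building block}
Let $u=O_s(\delta K)$ be divergence-free, with $u=O_s(1)$ where $\theta\ne1$. Let $\Xi$ be the set of vectors $e_i$ and $e_i\pm e_j$, $i<j$. Define
\[
\cN(v)=\partial_tv-\Delta v+\D(v\otimes v+u\odot v).
\]

\begin{proposition}\label{prop:pulse}
Let $h$ be a weight, $\xi\in\Xi$, and $B$ a block of $G_q$ disjoint from $\Supp\xi$. Let $b=O_s(h^{1/2})$ be a nonzero function supported within time $\la/4$ of $I_q$. Suppose that
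\[
h\sim a^2\sigma^{-m}\quad\text{and}\quad u^B=O_s(\delta)\qquad\text{on }\Supp b .
\]
Then there is a divergence-free, zero-mean field $v=U+w^f+w^p$, vanishing where $\theta=0$, with the following properties.
\begin{enumerate}
\item[(a)] $\cN(v)\equiv\D(\Sigma+E)$ with symmetric $E\in\cF(K^2)$ and $\Sigma\in\cS(\ka^Ch)$, and
\[
\langle\Sigma\rangle=b^2\xi\otimes\xi+O_s(\delta\ka^Ch).
\]
The time support of $\Sigma$ lies within distance $\lesssim\ka/\delta$ of that of $b$.
\item[(b)] $U\in\cF(K^2)$, $w^f\in\cF(K)$ and $w^p=\tO(K\varpi1_{\Supp b})$. The components of $U$ outside $G_{q-1}\cup G_q\cup\Supp\xi$ are $\tO(1)$.
\item[(c)] $v$ is negligible where $\tau\notin[-1,2\ka^2]$.
\end{enumerate}
In an exceptional step the same holds, except that the bound for $\|D^kE\|_{\Box'}$ is multiplied by $K$.
\end{proposition}

The proposition also holds with $\tau$ shifted by a constant. The rest of this section proves it. Until Section \ref{sec:exc} the step is not exceptional.

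\subsection{The decaying Mikado flow}\label{sec:mikado}
Fix an even, nonzero $\psi_0\in C_c^\infty(\{|z|<1\})$ and put
\[
\psi(z)=\ka^{-2}\psi_0(z)\sin\ka z_1,\qquad A=\frac{(2\ka^3\sigma^m)^{1/2}}{\|\nabla\psi\|_{L^2(\RR^m)}}\,b .
\]
Then $\psi$ has zero mean and $A=O_s(\ka^3a)$. By Plancherel's theorem,
\begin{equation}\label{eq:norm}
\ka^{-3}A^2\int_0^\infty\fint_{\TT^m_\sigma}|e^{\tau\Delta}\Delta\psi|^2\,dz\,d\tau=b^2 .
\end{equation}

We use \emph{profiles} $\Psi(x,t,z,\tau)$, with $(x,t)\in\Supp b$, $z\in\TT^m_\sigma$ and $\tau\ge0$. They are evaluated at $z=x_B$ and $\tau=t-\ell(x)/c$. A bar denotes the mean in $z$. A profile has \emph{size $\beta$} if all its derivatives with respect to $(D_s,\ka^{-1}\nabla_z,\ka^{-2}\partial_\tau)$ are $\lesssim\beta\varpi(z)e^{-\tau/\ka}$.

If $f$ has zero mean on $\TT^m_\sigma$ and $|f|\le\varpi$, then
\begin{equation}\label{eq:heat}
|e^{\tau\Delta}f|\lesssim(\log\sigma)\,e^{-\tau/\sigma^2}\varpi .
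\end{equation}
For $\tau\le\sigma^2$ this holds because the maximal function of $\varpi$ is $\lesssim\varpi\log\sigma$. For $\tau\ge\sigma^2$ it follows from the spectral gap and $\varpi\gtrsim\sigma^{-m}$. Since $\sigma^2\log\sigma\ll\ka$, each of the operators $\Delta_z^{-1}$ and $\int_0^\tau e^{(\tau-s)\Delta_z}\,ds$ multiplies the size of a zero-mean profile by at most $\ka$.

For a vector profile $\Psi$ without $B$-components, define the divergence-free field
\[
\mathcal W\Psi=\Delta_B\Psi-\nabla_B\D\Psi ,
\]
where the derivatives are total derivatives. Since $\ka^2/c\le1/K$, a total derivative in a direction outside $B$ multiplies the size by $1/K$. In a direction of $B$ it equals $\nabla_z$ plus a term of that kind. So if $\Psi$ has size $\beta$, then $\mathcal W\Psi-\Delta_z\Psi$, which includes the $B$-components, has size $\ka\beta/K$.

Let $\Psi$ have size $\ka^3a$, and let $w=\mathcal W\Psi$. The $B$-components of
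\[
\cN(w)=\partial_tw-\Delta w+(u+w)\cdot\nabla w+w\cdot\nabla u
\]
have size $\ka^C$, because $w^B$ does and $\nabla u^B=O_s(\delta/K)$. The other components are
\[
(\partial_\tau-\Delta_z)\Delta_z\Psi+\cB(\Psi),
\]
where $\cB$ is a sum of linear and quadratic terms. Each of them carries a factor $\delta\ka^C$:
\begin{itemize}
\item the slow time derivative and $\nabla u$ give $\delta$;
\item the remaining viscous terms give $\ka^C/K$;
\item transport along $B$ is by velocities of size $\delta\ka^C$;
\item transport in the other directions is by velocities of size $\delta\ka^CK$, and the derivative gives $1/K$.
\end{itemize}
Hence, if $\Psi$ and $\Psi'$ have size $\ka^3a$ and their difference has size $\beta$, then $\cB(\Psi)-\cB(\Psi')$ has size $\delta\ka^C\beta$.

Define $\Psi_0=A\,e^{\tau\Delta}\psi\,\xi$ and
\[
\Psi_{i+1}=\Psi_0-\int_0^\tau e^{(\tau-s)\Delta_z}\Delta_z^{-1}\big(\cB(\Psi_i)-\overline{\cB(\Psi_i)}\big)\,ds .
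\]
By induction $\Psi_{i+1}-\Psi_i$ has size $\ka^3a(\delta\ka^C)^{i+1}$. Put $\Psi=\Psi_{J+1}$. Then $\overline\Psi=0$, $\Psi|_{\tau=0}=A\psi\xi$, and
\begin{equation}\label{eq:relax}
\cN(\mathcal W\Psi)-\overline{\cB(\Psi_J)}\ \text{ has size }\ka^C,\qquad\Psi-\Psi_0\ \text{ has size }\delta\ka^Ca .
\end{equation}

Let $\chi_1$ be smooth, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$. Put $\chi_2(\tau)=\chi_1(c\tau)\chi_1(2-\tau/\ka^2)$, and define, periodically in $\tau$,
\[
w^p=\mathcal W(\chi_2\Psi),\qquad\mathsf m=\chi_2\overline{\cB(\Psi_J)} .
\]
The field $w^p$ obeys the bound in (b). The cutoff at $\tau\sim\ka^2$ has a negligible effect, owing to the factor $e^{-\tau/\ka}$. We call $\{0\le c\tau\le1\}$ the \emph{layer}. There $\Psi-A\psi\xi=\tO(\varpi/K)$, and $\chi_1$, $\chi_1'$ below are evaluated at $c\tau$. We obtain
\begin{align}
\cN(w^p)-\mathsf m&=\tO(\varpi)&&\text{outside the layer},\label{eq:out}\\
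\cN(w^p)-\mathsf m&=\partial_tw^p+\tO(K^2\varpi)&&\text{in the layer},\label{eq:in}\\
w^p&=A\big(\chi_1\Delta\psi\,\xi+\chi_1'\ell(\xi)\nabla\psi\big)+\tO(\varpi)&&\text{in the layer}.\label{eq:wp}
\end{align}
All these fields are supported in $\Supp b$. Moreover $\nabla\mathsf m$ is $\tO(\varpi)$ outside the layer and $\tO(K\varpi)$ inside. By \eqref{eq:count} and Lemma \ref{lem:tools}(i),
\begin{equation}\label{eq:Qm}
Q\mathsf m\in\cF(K^2).
\end{equation}

\subsection{The array of rings}
Let $\sH=G_{q-1}\cup Y_q\cup B\cup\Supp\xi$ and $n=|\sH|$. Let $\sF$ be the set of remaining coordinates. Choose $y_1,\dots,y_N$ in $Y_q\setminus\Supp\xi$. Apply Proposition \ref{prop:amp} in the coordinates $\sH$, with $z=x_B$ and $f=\Delta\psi\,\xi$. By \eqref{eq:m} we have $N(n-m+2)\le m/m_0$, so $\sigma^{N(n-m+2)}\le\ka^{1/8}$. Thus the chain has length $L\le\ka^2$, its members have size $\ka$, and its errors have size $\ka^{-N}\lesssim1/K$.

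For $1\le\nu\le L$, the $\nu$-th \emph{slab} is the set where $c\tau\in\sigma[\nu-L-1,\nu-L]$. Suppose $T_\nu$ is a passage along a line of direction $e^\nu$. On every lift of this line to $\RR^\sH$, mark the points at which $c\tau=\sigma(\nu-L-\frac12)$ modulo $c\ka^3$. Let $X_i(t)$ be all the marked points. Those in the $\nu$-th slab move with velocity $c\theta e^\nu$. The balls of radius $\sigma/(10n)$ about the $X_i$ are disjoint, and each lies in the middle fifth of its slab.

Let $\vartheta$ be a cutoff adapted to the sides of $\Box_q$, equal to $1$ on $\Supp b+\Box_q$ and supported in $\Supp b+2\Box_q$. Let $\Omega=\Supp b+3\Box_q$, so that $h\sim a^2\sigma^{-m}$ on $\Omega$. Put
\[
\rho_0=\la^{-10/m}\ge\ka^{-1/4},\qquad\rho=\rho_0+(1-\rho_0)\vartheta .
\]
The ring at a point $X_i$ of the $\nu$-th slab has parameters
\[
\rho_i=\rho(X_i,x_\sF,t),\qquad\mathbf c_i=\theta(t)\big(ce^\nu-u^\sH(X_i,x_\sF,t)\big).
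\]
So the rings shrink where they are not needed. Let $\mu_i$, $V_i$, $\pi_i$ be the fields of Section \ref{sec:rings} with these parameters, evaluated at $x_\sH-X_i$. Define
\[
\mu=\sum_i\mu_i,\qquad U=\PP Q\mu,\qquad U^\circ=\sum_i\chi\Big(\frac{x_\sH-X_i}\sigma\Big)V_i .
\]
The box $\Box_q$ has side $K^2$ in the directions $\sF$ and $e^\nu$, and $\nabla u=O_s(\delta)$. Therefore
\begin{equation}\label{eq:slowring}
\nabla_\sF\mu_i=\tO(1),\qquad\nabla_\sF\pi_i=\tO(K^2),\qquad(\partial_t+\dot X_i\cdot\nabla)\mu_i=\tO(K^2).
\end{equation}

Near $X_i$, the fields $\mu$ and $U^\circ$ are $O(c(1+|x_\sH-X_i|/\rho_i)^{-n})$. On $\Omega$ we apply \eqref{eq:count} to each of the $L$ slabs. Outside $\Omega$ we have $\rho_i=\rho_0$, and integration in $x_B$ gives the factor $\rho_0^m=\la^{-10}$. Hence
\begin{equation}\label{eq:UF}
\mu,\ U^\circ,\ U\in\cF(K^2).
\end{equation}
The same argument applies to any field that is $\tO(K^2)$ and is supported in the \emph{cores} $\{|x_\sH-X_i|\le\mathsf r\rho_i\}$.

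We claim that
\begin{equation}\label{eq:compare}
P\mu=O(1),\qquad U-U^\circ=\tO(1),\qquad U\text{ is negligible where }|c\tau|\ge\ka^4 .
\end{equation}
The key fact is that $c\sigma^{-n}\le c\sigma^{-m}\lesssim\delta$, which holds because $h\lesssim1$. The $X_i$ are separated by distances $\gtrsim\sigma$, so the first claim follows.

Away from the origin, the kernel of $\PP Q$ on $\RR^d$ is $\lesssim|x|^{-d}(1+|x|/\ka)^{-k}$ for every $k$. This gives the third claim. It also shows that the rings at distance more than $\sigma/(20n)$ from a point $x^0$ contribute $\lesssim c\sigma^{-n}\log\ka$ to $U(x^0)$, and they contribute no more to $U^\circ(x^0)$. At most one ring $i$ remains. Freeze its parameters at $x_\sF=x_\sF^0$. By \eqref{eq:slowring} and the kernel bound, this changes $\PP Q\mu_i(x^0)$ by $\lesssim\delta^{-C}$. For the frozen ring, $\PP Q\mu_i=V_i-PV_i$ and $|PV_i|\lesssim c\ka^{-n}\log\ka\lesssim1$. The same argument applies to $D^k\mu_i$. This proves \eqref{eq:compare}, and with it the statements on $U$ in (b) and (c).

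\subsection{The flow inside the front}
Here $\theta=1$. Let $\mathbf V=c\sum_iV^\sigma(x_\sH-X_i)$, where the rings of the $\nu$-th slab have axis $e^\nu$. Near $\Supp b$ we have $\rho_i=1$ and $\mathbf c_i=ce^\nu+O(K)$. So \eqref{eq:compare} gives
\begin{equation}\label{eq:UV}
U-\mathbf V=\tO(K)\qquad\text{on }\Supp b .
\end{equation}
On each periodic copy of the $\nu$-th slab, let $\Phi_t$ be the flow of the terms of $\mathbf V$ in that copy, started before they arrive. Define there
\[
\tilde\alpha=(\Phi_t)_*\alpha_{\nu-1}+\chi_1\big(c\tau-\sigma(\nu-L)+1\big)\big(\alpha_\nu-(T_\nu)_*\alpha_{\nu-1}\big).
\]
Each particle meets at most one ring of the slab. By Lemma \ref{lem:drift}, the first term equals $\alpha_{\nu-1}$ ahead of the rings and $(T_\nu)_*\alpha_{\nu-1}$ behind them. So $\tilde\alpha$ is smooth across the slabs, and it passes from $0$ to $\Delta\psi\,\xi$. It is $O(\ka)$, it is supported in $\{|x_B|\le2\}$ modulo $\sigma$, and
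\[
\partial_t\tilde\alpha+\mathcal L_{\mathbf V}\tilde\alpha=O(c/K).
\]
Define $w^f=\PP Q\alpha$, where
\[
\alpha=\begin{cases}A\tilde\alpha&\text{in the slabs},\\A\big((1-\chi_1)\Delta\psi\,\xi-\chi_1'\ell(\xi)\nabla\psi\big)&\text{in the layer},\\0&\text{elsewhere}.\end{cases}
\]
The field $\alpha$ is smooth, and $\alpha,w^f\in\cF(K)$ by \eqref{eq:count}. Since $\nabla A=\tO(1)$, and by \eqref{eq:wp},
\begin{equation}\label{eq:front}
\partial_t\alpha+\mathcal L_{\mathbf V}\alpha=\tO(K^2\varpi)\ \text{ in the slabs},\qquad\partial_t(\alpha+w^p)=\tO(K^2\varpi)\ \text{ in the layer}.
\end{equation}

Locally, $\alpha$ is the real part of $e^{i\ka\varphi}$ times an amplitude. The phase $\varphi$ is $z_1$ or $z_1\circ\Phi_t^{-1}$. It has bounded derivatives and $|\nabla\varphi|\gtrsim1$. The spatial derivatives of the amplitude are all $\lesssim K^2$. Repeated integration by parts shows that $P_{\sqrt\ka}\alpha$ is negligible. Thus $w^f$ equals $\PP(1-P_{\sqrt\ka})\alpha$ up to a negligible field. This has two consequences.

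First, $w^f$ is negligible at distance at least $1$ from $\Supp\alpha$. In particular it is negligible on the cores, and (c) follows. Second, $P(U\odot w^f)$ is negligible. Indeed, each spatial derivative of $\mu$ costs at most $\rho_0^{-1}\le\ka^{1/4}$, so $(1-P_{\sqrt\ka/4})U$ is negligible.

\subsection{The low frequencies}
We split
\begin{equation}\label{eq:split}
\cN(v)=\D(\mathsf T_1+P\mathsf T_2)+\cN',
\end{equation}
where
\begin{gather*}
\mathsf T_1=w^f\otimes w^f+w^f\odot(w^p+u)+U\odot w^p,\qquad\mathsf T_2=U\otimes U+w^p\otimes w^p,\\
\cN'=\partial_tv-\Delta v+Q\D\mathsf T_2+\D(u\odot U+u\odot w^p+U\odot w^f).
\end{gather*}
The terms of $\mathsf T_1$ that contain $w^f$ lie in $\cF(K^2)$. On the support of $w^p$ we have $U^\circ=0$, so $U\odot w^p\in\cF(K)$ by \eqref{eq:compare} and \eqref{eq:count}. Hence $\mathsf T_1\in\cF(K^2)$.

By Lemma \ref{lem:tools}(iii), $P(w^p\otimes w^p)$ differs from $\Sigma^p:=P\,\overline{w^p\otimes w^p}$ by a negligible field. The $D_\tau$-derivatives of $\overline{w^p\otimes w^p}$ are $\lesssim\ka^Ca^2\sigma^{-m}1_{\Supp b}\lesssim\ka^Ch$. The layer has length $1/c$ in $\tau$, so \eqref{eq:norm} and \eqref{eq:relax} give
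\[
\big\langle\overline{w^p\otimes w^p}\big\rangle=b^2\xi\otimes\xi+O_s(\delta\ka^Ch).
\]
By Lemma \ref{lem:tools}(i), applying $P$ changes this by $O_s(\ka^Ch/K)$. So $\Sigma^p$ has the properties required of $\Sigma$.

By \eqref{eq:UF} and \eqref{eq:compare}, $U\otimes U-U^\circ\otimes U^\circ\in\cF(K^2)$. Let $\chi_3(t)$ be a cutoff at scale $\ka/\delta$, equal to $1$ on the time projection of $\Omega$. Where $\chi_3\ne1$, all rings have size $\rho_0$, and $P(U^\circ\otimes U^\circ)=O(c^2\rho_0^m)=O(\la^{-9})$. This is an acceptable error.

On the support of $\chi_3$ we have $\theta=1$. There the $\nu$-th slab contributes $f_\nu(x,t;x_\sH-cte^\nu)$ to $U^\circ\otimes U^\circ$, where
\[
f_\nu(x,t;\zeta)=\sum_X\big(\chi(\cdot/\sigma)V_{\mathbf c,\rho}\big)^{\otimes2}(\zeta-X).
\]
Here $X$ runs over the fixed points $X_i-cte^\nu$, and the parameters $\mathbf c$, $\rho$ are evaluated at $(x_\sH-\zeta+X,x_\sF,t)$. The function $f_\nu$ is periodic in $\zeta$ under $\sigma\ZZ^\sH\cap\{\ell=0\}$. Its bounds are unchanged by $D_s$ and by $\ka^{-1}\nabla_\zeta$, because $|D_s^k\rho|\lesssim\ka^{-k}\le\rho_0^k$.

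The mean of $f_\nu$ over translates of $\{\ell=0\}$ depends on $\zeta$ only through $\ell(\zeta)=-c\tau$. Call it $\bar f_\nu(x,t,\tau)$. Averaging first in $\zeta_B$, we bound its $D_\tau$-derivatives by $c^2\sigma^{-m}$ on $\Omega$ and by $c^2\rho_0^m$ elsewhere. Both are $\lesssim c^2h/a^2=\delta ch$. The $\bar f_\nu$ have disjoint supports, which fill a fraction at most $1/c$ of the period in $\tau$. Hence
\[
\Sigma^U:=\chi_3P\sum_\nu\bar f_\nu\in\cS(\delta\ka h).
\]
Set $\Sigma=\Sigma^p+\Sigma^U$. By Lemma \ref{lem:tools}(iii), $P\mathsf T_2-\Sigma\in\cF(K^2)$.

\subsection{The high frequencies}
We first check that $P_0\cN'$ is negligible. We have $P_0Q=0$, which disposes of $U$, $w^f$ and $Q\mathsf T_2$. The profiles $w^p$ and $u\odot w^p$ have zero mean in $z$, so Lemma \ref{lem:tools}(iii) applies to them. The term $u\odot U$ is covered because $(1-P_{\ka^{-2}})u$ is negligible. The term $U\odot w^f$ was treated above.

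Write $f\simeq g$ if $f-g$ is a gradient plus an element of $\cF(K^2)$. This relation is preserved by $Q$. It suffices to prove $\cN'\simeq0$. Indeed, if $\cN'\equiv f\in\cF(K^2)$, then
\[
\cN'\equiv\D\mathcal R\big((1-P_0)f+P_0\cN'\big),
\]
and this stress lies in $\cF(K^2)$. Together with \eqref{eq:split} this gives (a).

\emph{The rings.} We have $\dd U=\dd\mu-\dd P\mu$. The fields $\Delta U$, $\iota_U\dd u$ and $\iota_U\dd P\mu$ lie in $\cF(K^2)$ by \eqref{eq:UF} and \eqref{eq:compare}. So does the commutator $\iota_uQ\dd\mu-Q\iota_u\dd\mu$, since $\nabla u=O(1)$. By \eqref{eq:lamb},
\[
\partial_tU-\Delta U+Q\D(U\otimes U)+\D(u\odot U)\simeq Q\big(\partial_t\mu+\iota_{U+u}\dd\mu\big).
\]
On the $i$-th core, \eqref{eq:compare} and the definition of $\mathbf c_i$ give
\[
(U+u)^\sH=V_i-\mathbf c_i+\dot X_i+\tO(1).
\]
Here we used that $u=O_s(1)$ where $\theta\ne1$. By \eqref{eq:slowring}, the terms with a derivative in $x_\sF$ are $\tO(K^2)$. Let $\dd_\sH$ be the differential in $x_\sH$. Using \eqref{eq:slowring} and \eqref{eq:ring},
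\begin{align*}
\partial_t\mu_i+\iota_{U+u}\dd\mu_i&=-\dot X_i\cdot\nabla\mu_i+\iota_{\dot X_i}\dd_\sH\mu_i+\iota_{V_i-\mathbf c_i}\dd_\sH\mu_i+\tO(K^2)\\
&=\nabla(\pi_i-\dot X_i\cdot\mu_i)+\tO(K^2).
\end{align*}
The errors are supported in the cores. So the ring terms are $\simeq0$.

\emph{The front and the Mikado flow.} The remaining terms of $\cN'$ are
\[
\big[\partial_tw^f-\Delta w^f+\D(U\odot w^f)\big]+\big[\cN(w^p)-P\D(w^p\otimes w^p)\big].
\]
Up to negligible fields, the first bracket is unchanged by $Q$, and the second equals $Q\cN(w^p)$.

We have $\Delta w^f\in\cF(K)$. Also $\iota_{w^f}\dd U\in\cF(K)$, because $w^f$ is negligible on the cores and $P\mu=O(1)$. Since $\dd w^f-\dd\alpha$ is negligible, \eqref{eq:UV} gives $\iota_U\dd w^f\simeq\mathcal L_{\mathbf V}\alpha$. By \eqref{eq:lamb}, the remaining terms are therefore
\[
\simeq Q\big(\partial_t\alpha+\mathcal L_{\mathbf V}\alpha+\cN(w^p)-\mathsf m\big)+Q\mathsf m .
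\]
The field in parentheses is supported in $\Supp b$. By \eqref{eq:front} and \eqref{eq:in}, it is $\tO(K^2\varpi)$ in the slabs, where $w^p=\mathsf m=0$, and in the layer, where $\mathbf V=0$. Elsewhere it is $\tO(\varpi)$ by \eqref{eq:out}. So it lies in $\cF(K^2)$ by \eqref{eq:count}. With \eqref{eq:Qm} we conclude that $\cN'\simeq0$.

\subsection{Exceptional steps}\label{sec:exc}
Set $U=w^f=0$. In the definition of $\chi_2$ replace $\chi_1(c\tau)$ by $\chi_1(K\tau)$, so that the layer becomes $\{0\le\tau\le1/K\}$. Then \eqref{eq:out}, the bound for $w^p$ and the estimates of $\Sigma^p$ still hold. Now $\nabla\mathsf m=\tO(\varpi)$ everywhere, so \eqref{eq:Qm} holds too. In the layer, $\cN(w^p)-\mathsf m=\tO(K^2\varpi)$. By Lemma \ref{lem:tools}(ii), this contributes $\lesssim\delta^{-C}r_q/K$ to the norms $\|D^k\cdot\|_{\Box'}$, which is the stated loss. The rest of the argument is unchanged, and Proposition \ref{prop:pulse} is proved. \qed

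\section{Proof of Proposition \ref{prop:main}}\label{sec:proof}
We mollify the solution and build a weight that dominates the stress. We then cancel the stress in $J$ rounds, each of which gains a factor $\delta^{1/2}$. In each round the mean in $\tau$ is cancelled by pulses, and the oscillation in $\tau$ by a temporal corrector as in \cite{CL22}. Repeating this within one stage is similar to the Newton steps of \cite{GR}.

\subsection*{Step 1: The weight and the mollification}
For $f\ge0$ let
\[
\mathsf Mf(x,t)=\sup_{(x,t)+\Box_q}f+\frac{\mathsf k*f(x,t)}{\int\mathsf k}.
\]
This operator is sublinear. Since $2\Box_q$ is covered by $2^{d+1}$ translates of $\Box_q$, we have $\|\mathsf Mf\|_{\Box_q}\le2^{d+2}\|f\|_{\Box_q}$. Put
\[
h=r_q+\sum_{i\ge0}2^{-(d+3)i}\,\mathsf M^i[R_q].
\]
Then $[R_q]\le h$ and $\mathsf Mh\lesssim h$. By (H1), (H2) and \eqref{eq:rbound}, the functions $h_j=\delta^{j/2}h$, $0\le j\le J$, are weights.

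Let $u$ and $S_0$ be the mollifications of $u_q$ and $R_q$ at scale $K$ in space and $1/\delta$ in time. We use a compactly supported kernel whose moments of orders $1,\dots,k_0$ vanish. By (H1) and (H4), $u$ satisfies the assumptions of Section \ref{sec:pulse}. Also $S_0=O_s(h)$, so $S_0\in\cS(h_0)$. Since $D_s=\delta\mathcal D_q$ and $\delta^{k_0}\lesssim K^{-4}$, Taylor's formula gives
\begin{equation}\label{eq:moll}
|D_s^k(u_q-u)|\lesssim K^{-3},\qquad|D_s^k(R_q-S_0)|\lesssim K^{-4}h\qquad(k\le k_0).
\end{equation}

\subsection*{Step 2: Decompose the stress}
Suppose that a symmetric $S_j\in\cS(h_j)$ has been constructed, where $j<J$, and that its time support lies within distance $\lesssim\ka/\delta$ of $I_q$.

The matrices $\xi\otimes\xi$, $\xi\in\Xi$, span the symmetric matrices, and $\Id$ is a combination of all of them with positive coefficients. So there are smooth functions $\Gamma_\xi$ with $S=\sum_\xi\Gamma_\xi(S)^2\xi\otimes\xi$ for $S$ near $\Id$.

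Tile space-time by translates $\fb$ of $\Box_q$. Take a partition of unity $\sum\chi_\fb^2=1$ adapted to the tiles, with $\Supp\chi_\fb\subset\frac32\fb$. Color the tiles with $2^{d+1}$ colors so that cutoffs of the same color have disjoint supports. Keep only the tiles for which $\chi_\fb$ meets the time support of $S_j$. Let $\varrho_\fb$ be a large constant times $\sup_{2\fb}h_j$, and put
\[
b_{\fb,\xi}=\chi_\fb\,\varrho_\fb^{1/2}\,\Gamma_\xi\big(\Id-\langle S_j\rangle/\varrho_\fb\big)=O_s(h_j^{1/2}).
\]
With $\varrho=\sum\chi_\fb^2\varrho_\fb$ we have
\begin{equation}\label{eq:cancel}
\sum_{\fb,\xi}b_{\fb,\xi}^2\,\xi\otimes\xi=\varrho\Id-\langle S_j\rangle .
\end{equation}

For each pair $(\fb,\xi)$, choose a power of two $\sigma$ with $a^2\sigma^{-m}\sim\varrho_\fb$. It lies in the range fixed in Section \ref{sec:setting}. Choose also a block $B$ of $G_q$, disjoint from $\Supp\xi$, with $u^B=O_s(\delta)$ on $\frac32\fb$. This is possible by (H3), since $\Supp\xi$ meets at most two blocks.

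Add up the $b_{\fb,\xi}$ that have the same color and the same $\xi$, $\sigma$ and $B$. Apply Proposition \ref{prop:pulse} to each sum, with the weight $h_j$. All rounds together use $\lesssim\log\la$ pulses. We shift their phases by distinct multiples of $4\ka^2$, which fit in the period $\ka^3$.

Let $\Sigma_j$ be the sum of the tensors $\Sigma$ of this round. By \eqref{eq:cancel},
\begin{equation}\label{eq:round}
S_j+\Sigma_j\in\cS(\ka^Ch_j),\qquad\langle S_j+\Sigma_j\rangle-\varrho\Id=O_s(\delta\ka^Ch_j).
\end{equation}

\subsection*{Step 3: The temporal corrector}
Define $Z(x,t,\tau)$ by $\partial_\tau Z=S_j+\Sigma_j-\langle S_j+\Sigma_j\rangle$ and $\langle Z\rangle=0$. Put
\[
w_j^t=-\PP\D Z=-\PP\big(\D_xZ-c^{-1}(\partial_\tau Z)\nabla\ell\big).
\]
Both $Z$ and $\partial_\tau Z$ lie in $\cS(\ka^Ch_j)$. By \eqref{eq:S} and \eqref{eq:Ssup}, the $D_\tau$-derivatives of $Z$ and of $c^{-1}\partial_\tau Z$ are pointwise $\lesssim\ka^Ch_j$. Lemma \ref{lem:tools}(i) gives
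\begin{equation}\label{eq:wt}
w_j^t\in\cS(\ka^Ch_j/K),\qquad|D_\tau^kw_j^t|\lesssim\ka^Ch_j .
\end{equation}
Let $Z_t$ be the time derivative of $Z$ at fixed $\tau$, and define
\begin{align*}
S_{j+1}={}&\langle S_j+\Sigma_j\rangle-\varrho\Id-Z_t-\nabla w_j^t-(\nabla w_j^t)^T\\
&+w_j^t\odot\Big(u+\sum_{i<j}w_i^t\Big)+w_j^t\otimes w_j^t .
\end{align*}
By \eqref{eq:round}, \eqref{eq:wt} and $u=O_s(\delta K)$, every term lies in $\cS(\delta\ka^Ch_j)$. Hence $S_{j+1}\in\cS(h_{j+1})$. Its time support has grown by $\lesssim\ka/\delta$, so the next round can be carried out. By construction,
\begin{equation}\label{eq:tele}
\D(S_j+\Sigma_j)+\cN\Big(\sum_{i\le j}w_i^t\Big)-\cN\Big(\sum_{i<j}w_i^t\Big)\equiv\D S_{j+1}.
\end{equation}

\subsection*{Step 4: The new Reynolds stress}
Let $v_1,v_2,\dots$ be all the pulses, and let $E_1,E_2,\dots$ be their errors. Put
\[
w^t=\sum_{j<J}w_j^t,\qquad w=w^t+\sum_iv_i,\qquad u_{q+1}=u_q+w .
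\]
Proposition \ref{prop:pulse}(b), Lemma \ref{lem:tools}(ii) and \eqref{eq:wt} give
\begin{equation}\label{eq:w}
w=\tO(K^2),\qquad\|D^kw\|_{\Box'}\lesssim\delta^{-C}r_q .
\end{equation}
This implies \eqref{eq:incr}. Summing \eqref{eq:tele} over $j$, we see that \eqref{NSR} holds with
\[
R_{q+1}=(R_q-S_0)+(u_q-u)\odot w+S_J+\sum_iE_i+\sum_{i\ne i'}v_i\otimes v_{i'}+\sum_iw^t\odot v_i .
\]
We claim that for $k\le k_0$
\begin{equation}\label{eq:Rnew}
\|D^kR_{q+1}\|_\infty\lesssim\delta^{-C}K^2,\qquad\|D^kR_{q+1}\|_{\Box'}\lesssim\delta^{-C}K^{-2}r_q,
\end{equation}
with an extra factor $K$ in the second bound if the step is exceptional.

The first two terms obey these bounds by \eqref{eq:moll} and \eqref{eq:w}. Since $\delta^{J/2}\lesssim K^{-5}$, \eqref{eq:Ssup} gives $S_J=O(K^{-2}h)$. The $E_i$ are covered by Proposition \ref{prop:pulse}(a). Products of distinct pulses are negligible by (c). Since $w^t=\tO(1)$, its products with the fields $U$ and $w^f$ lie in $\cF(K^2)$.

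It remains to treat $w^t\odot w^p$, which is $\tO(K)$. Let $\omega(\tau)=\max_{k\le k_0}\sup_{x,t}|D_\tau^kw^t|$. By \eqref{eq:wt} and the second bound in \eqref{eq:S}, used with one more derivative, $\langle\omega^*\rangle\lesssim\ka^C/K$. The derivatives of $w^t\odot w^p$ are $\lesssim\delta^{-C}K\varpi\,\omega(\tau)1_{\Supp b}$. So Lemma \ref{lem:tools}(ii) gives the bound $\delta^{-C}r_qa^{-2}$, and \eqref{eq:Rnew} follows.

\subsection*{Step 5: Check the inductive hypotheses}
Passing to level $q+1$ divides velocities by $\la_{q+1}/\la_q\sim KM^2$ and stresses by the square of this number. In the variables of level $q$,
\[
\mathcal D_{q+1}\sim\big(\delta_{q+1}^{-1}M^{-1}\nabla,\ \delta_{q+1}^{-2}K^{-2}M^{-4}\partial_t\big).
\]
These coefficients are smaller than those of $D$, $D_s$ and $\mathcal D_q$. In the same variables, the sides of $\Box_{q+1}$ are comparable to $\ka_{q+1}/M$ in the coordinates of $G_q$, to $K$ in the others, and to $\ka_{q+1}\delta_{q+1}^{-1}K^{-2}M^{-4}$ in time. So $\Box_{q+1}$ lies in a fixed multiple of $\Box'$.

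By (H1), \eqref{eq:w} and \eqref{eq:Rnew}, at level $q+1$ we therefore have
\[
[u_{q+1}]\lesssim\delta^{-C}KM^{-2},\qquad[R_{q+1}]\lesssim\delta^{-C}M^{-4},\qquad\|[R_{q+1}]\|_{\Box_{q+1}}\lesssim\delta^{-C}K^{-4}M^{-4}r_q .
\]
By \eqref{eq:r}, $r_{q+1}\sim K^{-4}M^{-3}r_q$. In an exceptional step, both this and the last bound are multiplied by $K$. Since $\delta^{-C}\le M^{1/2}$, (H1) and (H2) hold for large $K_0$.

On a translate of $2\Box_{q+1}$ the phase varies by less than $1$. So all pulses but at most one are negligible there. Let $\xi$ be the direction of that pulse. The set $G_{q+1}$ is disjoint from $G_{q-1}\cup G_q$, and at least three of its blocks miss $\Supp\xi$. For such a block $B$, Proposition \ref{prop:pulse}(b) gives $w^B=\tO(K)$ on the translate. Together with (H1) for $u_q$, this gives $[u_{q+1}^B]\lesssim\delta^{-C}M^{-2}$ at level $q+1$, which proves (H3).

Finally, $w$ and $R_{q+1}$ vanish where $\theta=0$, which proves (H4). This completes the proof of Proposition \ref{prop:main}. \qed

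\appendix

\section{Proof of Lemma \ref{lem:ring}}\label{app:ring}
We adapt the variational method of Fraenkel and Berger \cite{FB}. Regard $\mathsf v(r,y)$ as a function on $\RR^{n+1}\times\RR$ that is radial in the first variable, and let $\Delta$ be the Laplacian of that space. A computation gives $\dd\mathcal V[\mathsf v]=-r\Delta\mathsf v\,\dd y\wedge\dd r$. The field $\mathcal V[\mathsf v]-(n-1)e$ has stream function $\Upsilon=r^{n-1}(\mathsf v-1)$.

Fix a smooth $f$ with $0\le f\le1$ that vanishes exactly on $(-\infty,1]$, and let $F(s)=\int_0^sf$. If
\begin{equation}\label{eq:EL}
-\Delta\mathsf v=\Lambda r^{n-3}f(\Upsilon)
\end{equation}
for some $\Lambda>0$, then $\iota_{\mathcal V[\mathsf v]-(n-1)e}\dd\mathcal V[\mathsf v]=\Lambda\nabla F(\Upsilon)$.

To solve \eqref{eq:EL}, we maximize
\[
\mathcal J(\mathsf v)=\int_{\RR^{n+2}}r^{-2}F(\Upsilon)
\]
over symmetric $\mathsf v\in\dot H^1(\RR^{n+2})$ with $\|\nabla\mathsf v\|_2\le E_0$. Here $E_0$ is so large that the supremum is positive. The integrand is at most $r^{n-3}(\mathsf v-1)_+$, and $|\{\mathsf v>1\}|\lesssim1$ by Sobolev's inequality.

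By Hardy's inequality, $\iint(|\nabla\mathsf v|^2+R^{-2}\mathsf v^2)\,dr\,dy\lesssim R^{-n}$ on the strip $R\le r\le2R$. The planar Sobolev inequality then gives $\iint|\mathsf v|^p\,dr\,dy\lesssim_pR^{2-np/2}$ there, for all $p\ge2$. Taking $p$ large, we obtain for every $k$
\begin{equation}\label{eq:tail}
\int_{\{r>R,\ \mathsf v>1\}}r^k\,\mathsf v\lesssim_kR^{-1}\qquad(R\ge1).
\end{equation}
In particular $\mathcal J$ is bounded.

By Steiner symmetrization, a maximizing sequence may be taken nonnegative, even in $y$ and nonincreasing in $|y|$. The sections $A_y=\{\mathsf v(\cdot,y)>1\}$ then satisfy $|A_y|\lesssim1/|y|$. Sobolev's inequality in $\RR^{n+1}$ gives
\[
\int_{|y|>Y}(\mathsf v-1)_+\lesssim\int_{|y|>Y}|A_y|^{\frac12+\frac1{n+1}}\|\nabla\mathsf v(\cdot,y)\|_2\,dy\lesssim Y^{-\frac1{n+1}}.
\]
This bound, \eqref{eq:tail} and Rellich's theorem show that a weak limit of the sequence is a maximizer.

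At the maximizer $\mathcal J>0$, so $f(\Upsilon)\not\equiv0$ and \eqref{eq:EL} holds with some $\Lambda>0$. By \eqref{eq:tail}, its right side lies in $L^p$ for all $1\le p<\infty$. Hence $\mathsf v$ is continuous and tends to $0$ at infinity. It follows that $\{\Upsilon\ge1\}$ is compact and disjoint from the axis, and $\mathsf v$ is smooth by elliptic regularity.

So $\mathsf v$ is the Newtonian potential in $\RR^{n+2}$ of a nonnegative, compactly supported function. It is therefore asymptotic to $c_0|x|^{-n}$ with $c_0>0$, together with all its derivatives. On $\{y=0\}$ this gives $r^n\,\mathcal V[\mathsf v]\cdot e\to-c_0$.

Divide $\mathsf v$ by $n-1$. Outside a ball, $V$ is curl-free, so it is the gradient of an axisymmetric function that tends to $0$ at infinity. Extend this function smoothly to an axisymmetric $\phi$ on $\RR^n$, and put $\mu=V-\nabla\phi$. Then \eqref{eq:ring} holds, with $\pi$ a multiple of $F(\Upsilon)$. \qed

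\section{Proof of Proposition \ref{prop:rigid}}\label{app:rigid}
Let the index $l$ denote spatial mollification at scale $l$, and put $\mathsf C_l=(u\otimes u)_l-u_l\otimes u_l$. Then
\[
\|u_l(t)\|_2^2+2\int_0^t\|\nabla u_l\|_2^2=\|u_l(0)\|_2^2+2\int_0^t\!\!\int\mathsf C_l:\nabla u_l .
\]
If $u\in L^4_{t,x}$, then $\mathsf C_l\to0$ in $L^2_{t,x}$. So $\nabla u_l$ is bounded in $L^2_{t,x}$, and the last term tends to $0$. If $u\in L^3_tW^{1/3,3}$, the commutator estimate of \cite{CET} bounds the last term by a multiple of $l^{-1}\sup_{|y|\le l}\|u(\cdot+y)-u\|_{L^3_{t,x}}^3$, which tends to $0$. In both cases \eqref{EE} follows. \qed

\end{document}
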